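\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand\A{\mathbb{A}}
\newcommand\CC{\mathbb{C}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\Qb{\overline{\QQ}}
\newcommand\G{\Gamma}
\newcommand\g{\gamma}
\newcommand\dt{\delta}
\newcommand\e{\varepsilon}
\newcommand\s{\sigma}
\newcommand\ph{\varphi}
\newcommand\Hc{\mathcal{H}}
\newcommand\Lc{\mathcal{L}}
\newcommand\Oc{\mathcal{O}}
\newcommand\Tc{\mathcal{T}}
\newcommand\one{\mathbf{1}}
\DeclareMathOperator\nr{nr}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Gal{Gal}
\newcommand\GL{\mathrm{GL}}
\newcommand\PGL{\mathrm{PGL}}
\newcommand\SL{\mathrm{SL}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

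\begin{document}

\title[Laplace spectra and automorphic spectra]{Laplace spectra and
automorphic spectra of congruence quotients for division algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider compact congruence quotients attached to a central
division algebra of any degree over any number field. We prove that
the Laplace spectrum on functions determines the multiplicity of
every irreducible representation of the isometry group, on average
over the genus of the quotient. It also determines the accompanying
Hecke eigenvalues, up to twists and automorphisms of the field. Hence
isospectral quotients are representation equivalent if each genus
consists of one isometry class. In general their multiplicities can
differ only through automorphic representations with a self-twist,
and by examples of Bartel and Page this exception cannot be removed.
The results apply to hyperbolic $3$-manifolds and to spaces of higher
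rank, and are unconditional. The proof combines the trace formula
with the counting theorem of Pila and Wilkie.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}
Let $D$ be a central division algebra of degree $n\geq2$ over a number
field $F$. Let $X$ be the symmetric space of
$D_\infty^\times/F_\infty^\times$, and let $G$ be the isometry group
of $X$. A congruence subgroup $\G$ of $D^\times/F^\times$ is a
cocompact lattice in $G$. For $n=2$ the quotients $\G\backslash X$
include the closed orientable congruence arithmetic hyperbolic
orbifolds of dimensions two and three, and the compact analogues of
Hilbert modular varieties. For larger $n$ they include quotients of
$\SL_n(\RR)/\mathrm{SO}(n)$ and of $\SL_n(\CC)/\mathrm{SU}(n)$.

Write $m(\pi,\G)$ for the multiplicity in $L^2(\G\backslash G)$ of an
irreducible unitary representation $\pi$ of $G$. Two lattices with the
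same multiplicities are called \emph{representation equivalent}.
Their quotients are then isospectral on functions and on forms of all
degrees \cite{DeG}. The classical examples of Vign\'eras \cite{Vi} and
Sunada \cite{Su} are of this kind.

Our aim is to go in the opposite direction, starting from the spectrum
on functions alone. This spectrum ignores all non-spherical
representations, and in higher rank it retains only one number from
each vector of eigenvalues of the invariant differential operators.
How much of the representation theory can be recovered from spectral
data is a problem raised in various forms in \cite{Pe},
\cite[\S4.1]{Ra10} and \cite[Questions 8.10 and 8.11]{LaLi}. Rajan
\cite{Ra07}, \cite{Ra10} asks further whether the spectrum determines
the arithmetic of the quotient.
\smallskip

A congruence group belongs to a finite family of locally conjugate
groups, its \emph{genus}, indexed by the components of an adelic
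quotient. Let $\G_1$ and $\G_2$ be congruence groups acting on $X$,
possibly for different fields and algebras, with genera of $h_1$ and
$h_2$ members. Our main result, Theorem~\ref{thm-main}, shows that if
$\G_1\backslash X$ and $\G_2\backslash X$ are isospectral on
functions, then
\begin{equation}\label{main}
\frac1{h_1}\sum_{\G\in\mathrm{gen}(\G_1)}m(\pi,\G)
=\frac1{h_2}\sum_{\G\in\mathrm{gen}(\G_2)}m(\pi,\G)
\qquad\text{for every }\pi.
\end{equation}
Nothing is assumed about the other members of the two genera. Here are
some consequences of the theorem.
\begin{enumerate}
\item[(i)] \emph{Representation equivalence.} If each genus consists
of a single isometry class, then isospectrality on functions implies
representation equivalence. This covers the principal congruence
subgroups and the groups of type $\G_0$ and $\G_1$ over all fields
with narrow class number prime to $n$.
\item[(ii)] \emph{Hyperbolic $3$-manifolds.} Among the hyperbolic
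$3$-manifolds as in (i), the spectrum on functions determines the
spectrum on $1$-forms, and hence the first Betti number. For
arbitrary congruence levels only dihedral forms can cause a
discrepancy.
\item[(iii)] \emph{Multi-eigenvalues.} Among the quotients of higher
rank as in (i), the Laplace spectrum determines the joint spectrum of
all $G$-invariant differential operators on $X$.
\item[(iv)] \emph{Hecke eigenvalues.} If $F$ has no non-trivial
automorphism, then \eqref{main} holds separately for each system of
Hecke eigenvalues, Satake parameters being taken up to scalars.
\end{enumerate}

For the hyperbolic plane it is known that isospectral lattices are
representation equivalent; see \cite{DR}. For hyperbolic spaces of
higher dimension, Pesce \cite{Pe} reached this conclusion assuming
isospectrality for all natural operators. Bartel and Page \cite{BP}
found congruence hyperbolic $3$-orbifolds that are isospectral on
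functions but not on $1$-forms. So the averages in \eqref{main} cannot
be omitted. Their paper, like \cite{Ra07}, starts with two members of
one genus and compares the spectra. In the converse direction, Katz
and McReynolds \cite{KM} prove rigidity results for certain congruence
hyperbolic manifolds of dimensions two and three; in dimension three
their rigidity statement uses the complex length spectrum. In higher
rank, Prasad and Rapinchuk \cite{PR} extract arithmetic information
from the Laplace spectrum under Schanuel's conjecture. Bhagwat,
Pisolkar and Rajan \cite{BPR} avoid the conjecture by taking
representation equivalence as their hypothesis. These last two papers
are concerned with the commensurability class, and not with
multiplicities at a given level.
\smallskip

We work with the geometric side of the trace formula. For each length,
the Laplace spectrum gives only the total contribution of the
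conjugacy classes of that length. Unrelated classes may have equal
lengths, and in higher rank one cannot decide when this happens, since
it is a quadratic relation between logarithms of algebraic numbers.
We therefore do not try to separate all classes. The weight of a class
has a product structure, and the level enters only through the factor
at a fixed finite set $S$ of primes. We confine the characteristic
polynomial to a prescribed small set at $S$, and let it grow at one
infinite place. In \S\ref{sect-iso} a counting argument shows that
such a family contains a class whose length is shared only by its
obvious companions. The polynomials obtained in this way are dense at
$S$. In the first stage of the comparison, \S\ref{sect-first}, this
gives an identity for all regular orbital integrals at $S$. The second
stage, \S\ref{sect-second}, extends it to singular classes. It then
applies to every term of the trace formula, whatever its behavior at
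infinity.

We do not treat non-congruence groups, nor algebraic groups other than
inner forms of type A.

\section{Preliminaries and statement of the results}

\subsection{Congruence quotients}\label{sect-cong}
Let $F$, $D$ and $n$ be as above. We write $\nr$ for the reduced norm,
$\A=F_\infty\times\A_f$ for the adeles of $F$, and
$D_\A=D_\infty\times D_f$. Let $R$ be the set of real places at which
$D$ ramifies. The group
\[ H=D_\infty^\times/F_\infty^\times \]
is a product of groups $\PGL_n(\RR)$, $\PGL_n(\CC)$ and
$\PGL_{n/2}(\mathbb H)$. A factor is compact only if $n=2$ and the
place is in $R$. We assume that $H$ is not compact. Let $\mathfrak g$
be the Lie algebra of the product of the non-compact factors, and let
$X$ be its symmetric space with the Killing metric. Then
$G=\mathrm{Aut}(\mathfrak g)$. The adjoint map $H\to G$ has compact
kernel and open image of finite index.

By a \emph{level} we mean an open subgroup $U\subset D_f^\times$ that
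contains $F^\times$ and is compact modulo the center. It determines
the cocompact lattice
\[ \G_U=(D^\times\cap U)/F^\times , \]
which we regard as a subgroup of $H$ and of $G$. Torsion is allowed.

Every congruence group $\G\subset D^\times/F^\times$ in the classical
sense has this form. Indeed, suppose that $\G$ contains with finite
index the image of the norm one units $\equiv1\bmod\mathfrak n$ of a
maximal order. By Chevalley's theorem \cite{Che} there is an ideal
$\mathfrak n'\subset\mathfrak n$ such that each unit
$\equiv1\bmod\mathfrak n'$ of $F$ is the $n$-th power of a unit
$\equiv1\bmod\mathfrak n$. Let $U_0$ be the intersection of the
finitely many $\G$-conjugates of the principal congruence subgroup of
level $\mathfrak n'$ in $D_f^\times$. If $\tilde\G$ is the inverse
image of $\G$ in $D^\times$, then $D^\times\cap U_0\subset\tilde\G$.
So $U=\tilde\G U_0$ is a level with $\G_U=\G$.

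\subsection{Genus and Hecke operators}
By strong approximation, $\nr$ induces a bijection from
$D^\times\backslash D_f^\times/U$ onto the finite abelian group
\[ C_U=\A^\times/F^\times\nr(D_\infty^\times U). \]
Put $h_U=|C_U|$. The \emph{genus} of $\G_U$ consists of the $h_U$
lattices $\G_{gUg^{-1}}$, where $g$ runs through representatives of
the double cosets. We have
\[ \Lc_U:=L^2(D^\times F_\infty^\times\backslash D_\A^\times/U)
=\bigoplus_g L^2(\G_{gUg^{-1}}\backslash H). \]

Let $S$ be a finite set of rational primes containing $2$. Write
$\A_f=F_S\times\A^S$ and $D_S=D\otimes_FF_S$, and let $\hat\Oc_S$ and
$\hat\Oc^S$ be the maximal compact subrings of $F_S$ and $\A^S$. We
take $S$ so large that $D_f^\times=D_S^\times\times\GL_n(\A^S)$, with
$K^S:=\GL_n(\hat\Oc^S)$ contained in $U$. Since $U$ is compact modulo
the center, its projection to $\GL_n(\A^S)$ lies in
$(\A^S)^\times K^S$.

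Let $\Hc(F)$ be the commutative convolution algebra of compactly
supported $K^S$-bi-invariant functions on the group of
$g\in\GL_n(\A^S)$ with $\det g\in(\hat\Oc^S)^\times$. It acts on
$\Lc_U$. A character $\lambda$ of $\Hc(F)$ is the same as a Satake
parameter, up to a scalar, at each finite place outside $S$.

We view an irreducible unitary representation $\pi$ of $G$ also as a
representation of $H$, of finite length. Frobenius reciprocity gives
$m(\pi,\G)=\dim\Hom_H(\pi,L^2(\G\backslash H))$. Let
$m_U(\pi,\lambda)$ be the dimension of the $\lambda$-eigenspace of
$\Hc(F)$ in $\Hom_H(\pi,\Lc_U)$. Then
\begin{equation}\label{sumlambda}
\sum_\lambda m_U(\pi,\lambda)=\sum_g m(\pi,\G_{gUg^{-1}}).
\end{equation}

\subsection{Results}
Consider two triples $(F_i,D_i,U_i)$, $i=1,2$, with the same Lie
algebra $\mathfrak g$. They have the same degree $n$, because the
simple factors of $\mathfrak g\otimes\CC$ are $\mathfrak{sl}_n(\CC)$.
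Changing the identification of the Lie algebras amounts to a
conjugation in $G$, and affects no multiplicity. We write $R_i$,
$\G_i$, $h_i$ for the objects attached to the $i$-th triple, and take
$S$ large enough for both. Put $F=F_1$ and $R=R_1$, and let
\[ J_i=\{\text{field isomorphisms }j:F\to F_i\text{ with }j(R)=R_i\}.\]
An element $j\in J_i$ transports a character $\lambda$ of $\Hc(F)$ to
a character $j\lambda$ of $\Hc(F_i)$.

\begin{thm}\label{thm-main}
Suppose that $\G_1\backslash X$ and $\G_2\backslash X$ have the same
Laplace spectrum on functions. Then $|J_1|=|J_2|>0$, and for all $\pi$
and $\lambda$
\begin{equation}\label{mainH}
\frac1{h_1}\sum_{j\in J_1}m_{U_1}(\pi,j\lambda)
=\frac1{h_2}\sum_{j\in J_2}m_{U_2}(\pi,j\lambda).
\end{equation}
In particular \eqref{main} holds.
\end{thm}

\subsubsection{Homogeneous levels}
We call $U$ \emph{homogeneous} if all lattices in the genus are
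conjugate in $G$. Examples are given in \S\ref{sect-hom}.

\begin{cor}\label{cor-hom}
If $U_1$ and $U_2$ are homogeneous, then $\G_1\backslash X$ and
$\G_2\backslash X$ are isospectral on functions if and only if $\G_1$
and $\G_2$ are representation equivalent in $G$.
\end{cor}

\subsubsection{Arbitrary levels}
We call $\pi$ \emph{cyclic for $U$} if its restriction to $H$ contains
the archimedean component of an automorphic representation $\Pi$ of
$D_\A^\times$ such that $\Pi^U\neq0$ and
$\Pi\cong\Pi\otimes(\omega\circ\nr)$ for a character $\omega\neq1$ of
$C_U$. For $n=2$ such $\Pi$ are dihedral, and belong to finitely many
quadratic extensions.

\begin{cor}\label{cor-cyc}
Under the hypothesis of Theorem~\ref{thm-main} we have
$m(\pi,\G_1)=m(\pi,\G_2)$ for every $\pi$ that is cyclic for neither
$U_1$ nor $U_2$.
\end{cor}

\section{Trace formula}
In this section we fix one triple $(F,D,U)$.

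\subsection{Statement of the trace formula}

\subsubsection{Types}
The reduced characteristic polynomial
\begin{equation}\label{poly}
P(x)=x^n+a_1x^{n-1}+\dots+a_{n-1}x+b
\end{equation}
of $\g\in D^\times$ is a power of an irreducible polynomial, and it
determines the conjugacy class of $\g$. Let $\mathcal P$ be the set of
all polynomials \eqref{poly} over $F$ with $b\neq0$ that are powers of
irreducible polynomials. The \emph{type} $[P]$ is the orbit of $P$
under $P(x)\mapsto z^nP(x/z)$, $z\in F^\times$, and $\iota(P)$ is the
order of the stabilizer. Each element of $D^\times/F^\times$ has a
type. Its inverse has type $[P^\vee]$, where the roots of $P^\vee$ are
the inverses of those of $P$.

A polynomial \emph{occurs} in $D$, or in $D_v$, if it is the reduced
characteristic polynomial of a semisimple element. By the theorem of
Albert, Brauer, Hasse and Noether, $P\in\mathcal P$ occurs in $D$ if
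and only if it occurs in every $D_v$.

\subsubsection{Orbital integrals}
If $P\in F_v[x]$ belongs to the semisimple element $\g\in D_v^\times$,
then $O_P(f)$ is the integral of $f(y^{-1}\g y)$ over $D_v^\times$
modulo the centralizer of $\g$. If $P$ does not occur in $D_v$, we put
$O_P(f)=0$. We use the same notation for sets of places.

The centralizer of $\g$ is an inner form of the corresponding
centralizer in $\GL_n(F_v)$. We choose a Haar measure on the latter,
and transport it to all inner forms by means of invariant differential
forms. For $P\in\mathcal P$ we let the maximal compact subgroups have
volume one at almost all places. If $P$ belongs to $\g\in D^\times$,
let $Z_\g$ be the centralizer of $\g$ modulo scalars, and let
$\tau(P)$ be the volume of $Z_\g(F)\backslash Z_\g(\A)$. Inner forms
have equal Tamagawa numbers \cite{Ko88}. So $\tau(P)$ is a positive
number that depends on $P$ and not on $D$.

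\subsubsection{Product structure}
We call $b\in F^\times$ \emph{admissible} if its valuations outside
$S$ are divisible by $n$. For such $b$ choose $z\in(\A^S)^\times$ with
$z^n\in b\,(\hat\Oc^S)^\times$, and put
\[ U_b=\{y\in D_S^\times:\ (y,z)\in U,\ \nr y\in b\,\hat\Oc_S^\times\},
\qquad T_b(g)=T(z^{-1}g)\quad(T\in\Hc(F)). \]
The set $U_b$ is compact and open, and may be empty. For the unit
element $T$ of $\Hc(F)$, the function $T_b$ is the characteristic
function $e_b$ of $zK^S$. A companion matrix shows that for separable
$P\in\mathcal P$
\begin{equation}\label{pos}
O_P(e_b)>0\quad\text{if }a_k\in z^k\hat\Oc^S\text{ for }1\leq k<n.
\end{equation}

\begin{prop}\label{prop-tf}
There is a constant $c_U>0$ such that for $\ph\in C_c^\infty(H)$ and
$T\in\Hc(F)$
\begin{equation}\label{tf}
\frac1{h_U}\tr(\ph\otimes T\mid\Lc_U)
=c_U\sum_{[P]}\frac{\tau(P)}{\iota(P)}\,
O_P(\ph)\,O_P(\one_{U_b})\,O_P(T_b).
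\end{equation}
Here $P$ runs through representatives of the types in $\mathcal P$
with admissible constant term $b$.
\end{prop}

\begin{proof}
Put $f=T*\one_U$. The quotient is compact, and the trace is the
integral of
\[ \sum_{\g\in D^\times/F^\times}\ph(x^{-1}\g x)\,f(y^{-1}\g y) \]
over $(x,y)\in(D^\times/F^\times)\backslash(H\times D_f^\times/U)$.
The integrand is invariant under the center in the variable $y$, and
$\A_f^\times\cap U$ has finite index in $\A_f^\times$. At the cost of
a positive constant we may therefore integrate $y$ over
$D_f^\times/\A_f^\times$. The centralizer of $\g$ in
$D^\times/F^\times$ contains $Z_\g(F)$ with index $\iota(P)$. So the
class of $\g$ unfolds to $\iota(P)^{-1}\tau(P)O_P(\ph)O_P(f)$.

On the elements whose reduced norm is $b$ times a unit at every finite
place, $f$ vanishes if $b$ is not admissible, and equals
$\one_{U_b}\otimes T_b$ otherwise. Finally, a polynomial that does not
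occur in $D$ fails to occur at some place, and contributes zero to
\eqref{tf}.
\end{proof}

\subsection{A single member of the genus}
Let $E_U/F$ be the abelian extension that corresponds to $C_U$.

\begin{lem}\label{lem-single}
Let $P$ be irreducible over $E_U$. Then the elements of type $[P]$ in
$\G_U$ contribute to $\tr(\ph\mid L^2(\G_U\backslash H))$ exactly the
term of $[P]$ on the right of \eqref{tf}, with $T_b=e_b$.
\end{lem}

\begin{proof}
We may assume that $P$ belongs to some $\g\in D^\times$. To obtain the
contribution for the lattice $\G_{gUg^{-1}}$, we insert in the
unfolded integral the proportion $\chi_g(y)$ of those
$w\in\A_f^\times/(\A_f^\times\cap U)$ for which $\nr(wy)=\nr g$ in
$C_U$. Let $t$ be a finite idele of the field $F(\g)$. The
substitution $y\mapsto ty$ replaces $\chi_g$ by $\chi_{t^{-1}g}$, and
changes nothing else. Since $F(\g)$ and $E_U$ are linearly disjoint,
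class field theory shows that $\nr t=N_{F(\g)/F}\,t$ takes all values
in $C_U$. So all $h_U$ lattices receive the same contribution.
\end{proof}

\subsection{Wave kernels}
For an embedding $\s:F\to\Qb\subset\CC$ let
$\alpha_{\s,1},\dots,\alpha_{\s,n}$ be the roots of $\s P$. Put
\begin{equation}\label{length}
u(P)=\bigl(|\alpha_{\s,k}^n/\s b|\bigr)_{\s,k},\qquad
\ell(P)=\sqrt{2/n}\;\|\log u(P)\|,
\end{equation}
with the Euclidean norm. Then $\ell(P)^2$ is the sum of the squares of
the numbers $\log|\alpha_{\s,k}/\alpha_{\s,l}|$. Hence an element
$\dt$ of type $[P]$ has translation length $\ell(\dt)=\ell(P)$ on $X$.

\begin{defn}
A polynomial \eqref{poly} is \emph{loxodromic} at an infinite place
$v\notin R$ if its $n$ roots have distinct absolute values. It is
loxodromic at $v\in R$ if its roots form $n/2$ non-real conjugate
pairs with distinct absolute values. It is \emph{loxodromic} if this
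holds at all infinite places.
\end{defn}

These conditions are open. A loxodromic polynomial occurs in
$D_\infty$.

Let $\Delta\geq0$ be the Laplacian of $X$ and $\rho$ the half-sum of
the positive roots. Let $k_t(x,y)$ be the distribution kernel of
$\cos(t\sqrt{\Delta-|\rho|^2})$ on $X$. For even
$\psi\in C_c^\infty(\RR)$, the kernel $\int\psi(t)k_t\,dt$ is given by
a function $\ph_\psi\in C_c^\infty(H)$ that is bi-invariant under a
maximal compact subgroup and has spherical transform
$\nu\mapsto\hat\psi(|\nu|)$. The trace of $\ph_\psi$ on
$L^2(\G\backslash H)$ depends only on the Laplace spectrum of
$\G\backslash X$. As an even distribution in $t$, it is the locally
finite sum over the conjugacy classes of $\G$ of
\[ W_\dt(t)=\int_{\G_\dt\backslash X}k_t(x,\dt x)\,dx , \]
where $\G_\dt$ is the centralizer of $\dt$. We have
$W_{\dt^{-1}}=W_\dt$. The next lemma goes back to \cite{Cha},
\cite{DuG} and \cite{DKV79}. We give the argument, since we allow
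torsion.

\begin{lem}\label{lem-wave}
\begin{enumerate}
\item[a)] $W_\dt$ is smooth at every $t>0$ other than $\ell(\dt)$.
\item[b)] If $P$ is loxodromic, then the distribution
$W_P:\psi\mapsto O_P(\ph_\psi)$ is not smooth at $t=\ell(P)$.
\end{enumerate}
\end{lem}

\begin{proof}
a) We may replace $\G_\dt$ by a torsion-free subgroup of finite index.
At a point $(t,\theta;x,\xi;y,\eta)$ of the wave front set of $k$ we
have $\theta\neq0$, and the geodesic flow for time $\pm t$ carries
$(x,\xi)$ to $(y,-\eta)$. Thus $k_t(x,\dt x)$ is a well defined
distribution on $\RR\times(\G_\dt\backslash X)$. Its support is proper
over $\RR$, by finite propagation speed and the compactness of
$\G\backslash X$. Integration over $x$ can leave a singularity at $t$
only if $\xi+\dt^*\eta=0$ at such a point with $y=\dt x$. In that case
$\dt$ translates a geodesic along itself over the distance $|t|$, and
so $|t|=\ell(\dt)$.

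b) Let $MAN$ be a minimal parabolic subgroup of $H$, and
$r=\dim A$. The class of $P$ contains an element $m\exp Y$ with
$m\in M$, with $Y\in\mathrm{Lie}(A)$ regular, and with $|Y|=\ell(P)$.
Harish-Chandra's descent formula shows that $O_P(\ph_\psi)$ is a
positive multiple of the Abel transform of $\ph_\psi$ at $Y$. The Abel
transform is the inverse Fourier transform on $\RR^r$ of
$\hat\psi(|\nu|)$. So $W_P$ is a positive multiple of the Euclidean
wave kernel at the point $Y$. For $t>0$ this is a non-zero multiple of
\[ t\,(t^2-|Y|^2)_+^{-(r+1)/2}\big/\,
\Gamma\bigl(\tfrac{1-r}2\bigr), \]
interpreted by analytic continuation. It is singular at $t=|Y|$.
\end{proof}

\section{Isolated lengths}\label{sect-iso}
We return to the two triples. The assertion of Theorem~\ref{thm-main}
is symmetric, so we assume from now on that
$d:=[F:\QQ]\geq[F_2:\QQ]$. Fix a finite Galois extension
$\Omega\subset\Qb$ of $\QQ$ that contains
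\begin{enumerate}
\item[1)] the images of $E_{U_1}$ and $E_{U_2}$, and hence those of
$F_1$ and $F_2$;
\item[2)] the roots of unity of degree at most $dn^2$ over $\QQ$;
\item[3)] the images of the finitely many quadratic extensions of $F$
that are unramified at all finite places outside $S$.
\end{enumerate}
A separable polynomial \eqref{poly} over $F$ is \emph{generic} if the
action on the roots $\alpha_{\s,k}$ maps $\Gal(\Qb/\Omega)$ onto
$\mathfrak S:=\prod_\s S_n$. This notion, and the way in which we
produce and use generic polynomials, are adapted from \cite{PR}. By a
\emph{progression} we mean a coset of $\mathfrak m^{\oplus(n-1)}$ in
$F^{n-1}$, where $\mathfrak m$ is a non-zero fractional ideal.

\begin{prop}\label{prop-iso}
Let $b\in F^\times$ be admissible, and positive at the places in $R$.
Every progression contains a vector $a$ such that the polynomial $P$
in \eqref{poly} is generic and loxodromic, and has the following
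property:
\begin{itemize}
\item[$(*)$] For $i=1,2$, each $\dt\in\G_i$ with $\ell(\dt)=\ell(P)$
has type $[jP]$ or $[jP^\vee]$ for some isomorphism $j:F\to F_i$.
\end{itemize}
\end{prop}

The proof occupies the rest of this section.

\subsection{A supply of polynomials}

\begin{lem}\label{lem-supply}
Let $b$ be as in Proposition~\ref{prop-iso}, and fix a progression.
For large $N$ it contains $\gg N$ vectors $a$, of size $O(N^{n^2})$ at
the infinite places, for which $P$ is generic and loxodromic.
\end{lem}

\begin{proof}
For large $p$, every factorization pattern of degree $n$ is realized
by a separable monic polynomial over $\mathbb F_p$ with any prescribed
non-zero constant term. Indeed, the \'etale algebra with that pattern
has at least $(p-1)^{n-1}$ elements of each non-zero norm, and only
$O(p^{n-2})$ of them have a repeated eigenvalue.

For each conjugacy class of $\mathfrak S$ choose a different large
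prime $p$ that splits completely in $\Omega$, and a prime
$\mathfrak P$ of $\Omega$ above it. The $d$ primes
$\s^{-1}\mathfrak P$ of $F$ are distinct. By prescribing $P$ modulo
these primes we can force the Frobenius element at $\mathfrak P$ into
the given class. A subgroup of a finite group that meets every
conjugacy class is the whole group. So the Chinese remainder theorem
gives a smaller progression in which all $P$ are generic. We work in
that progression.

Choose an infinite place $v_0$ with non-compact factor of $H$. At every
infinite place there are loxodromic polynomials with constant term
$b$. Let $B$ be a non-empty bounded open set of their coefficient
vectors in $\prod_{v\mid\infty,\,v\neq v_0}F_v^{n-1}$. A fractional
ideal is dense in $\prod_{v\mid\infty,\,v\neq v_0}F_v$, and is
cocompact in $F_\infty$. Hence there is $r_0$ such that the product of
$B$ with any ball of radius $r_0$ in $F_{v_0}^{n-1}$ meets the
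progression.

Let $\beta_1,\dots,\beta_n$ be the roots of a loxodromic polynomial at
$v_0$ with constant term $b$, in order of decreasing absolute value.
Put
\[ k_s=\#\{l:|\beta_l|<|\beta_s|\}-\#\{l:|\beta_l|>|\beta_s|\},
\qquad P_t(x)=\prod_{s}(x-\beta_st^{k_s}). \]
The $k_s$ are non-increasing, have sum zero, and are not all zero. So
$k_1+\dots+k_s\geq1$ for $0<s<n$. For $t\geq1$ the polynomial $P_t$
lies in $F_{v_0}[x]$ and has constant term $b$.

Add to $P_t$ any polynomial $\sum_{0<s<n}\eta_sx^{n-s}$ with
$|\eta_s|\leq r_0$. Let $k$ be one of the $k_s$, substitute $x=t^kw$,
and divide by $t^{\sum_l\max(k,k_l)}$. As $t\to\infty$, the polynomial
$P_t$ then tends to a monomial times $\prod_{k_l=k}(w-\beta_l)$. The
added terms are $O(1/t)$, since
\[ k(n-s)+k_1+\dots+k_s\leq\sum_l\max(k,k_l). \]
Thus the perturbed polynomial has roots $(\beta_s+o(1))t^{k_s}$, and
it is loxodromic at $v_0$ for large $t$.

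Each large integer $t\leq N$ now gives a polynomial of the required
kind. Some coefficient of $P_t$ is a Laurent polynomial in $t$ of
positive degree. So a given polynomial arises from only $O(1)$ values
of $t$.
\end{proof}

\subsection{Multiplicative relations}
We write the $\QQ$-vector space $\Qb^\times\otimes\QQ$ additively. Let
$\e_{\s,k}$ be the class of $\alpha_{\s,k}^n/\s b$, so that
$\sum_k\e_{\s,k}=0$. Let $V_\s$ be the span of the $\e_{\s,k}$ for
fixed $\s$, and put $V(P)=\sum_\s V_\s$. This space is stable under
$\Gal(\Qb/\QQ)$.

Suppose that $P$ is generic and loxodromic. One $V_\s$ is non-zero,
and hence all are. So $V_\s$ is the standard representation, of
dimension $n-1$, of the factor of $\mathfrak S$ with index $\s$. These
representations of $\mathfrak S$ are irreducible and pairwise
non-isomorphic, and $\Gal(\Qb/\QQ)$ permutes them transitively.
Therefore
\begin{equation}\label{irr}
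V(P)=\bigoplus_\s V_\s\ \text{ has dimension $d(n-1)$, and is
irreducible under }\Gal(\Qb/\QQ).
\end{equation}

\begin{lem}\label{lem-galois}
Let $P\in F[x]$ be generic and loxodromic, and let $P'\in F_i[x]$ be
monic of degree $n$, both with admissible constant term. If
$V(P)\cap V(P')\neq0$ and $\ell(P)=\ell(P')$, then $[P']$ equals
$[jP]$ or $[jP^\vee]$ for some isomorphism $j:F\to F_i$.
\end{lem}

\begin{proof}
We mark the objects belonging to $P'$ by a prime. By \eqref{irr} we
have $V(P)\subset V(P')$. On the other hand,
$\dim V(P')\leq[F_i:\QQ](n-1)\leq d(n-1)$. So the two spaces are equal,
$[F_i:\QQ]=d$, and $V(P')$ is the direct sum of the spaces $V'_{\s'}$,
each of dimension $n-1$. These are stable under $\Gal(\Qb/\Omega)$, so
each is one of the $V_\s$. This gives a Galois equivariant bijection
$\Hom(F_i,\Qb)\to\Hom(F,\Qb)$, which is induced by an isomorphism
$j:F\to F_i$. Replacing $P'$ by $j^{-1}P'$, we may assume that
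$P'\in F[x]$ and $V'_\s=V_\s$.

Fix $\s$. The $n$ vectors $\e'_{\s,k}$ span $V_\s$ and are permuted by
$S_n$. The orbit of a non-zero vector in the standard representation
has at least $n$ elements, with equality only for the multiples of the
$\e_{\s,k}$. After renumbering we have $\e'_{\s,k}=c\,\e_{\s,k}$ with
$c\in\QQ^\times$. By conjugation the same $c$ serves for all $\s$.
Hence $\ell(P')=|c|\,\ell(P)$, and $c=\pm1$. Replacing $P'$ by
$P'^\vee$ if necessary, we assume that $c=1$.

Put $\xi_k=\alpha'_{\s,k}/\alpha_{\s,k}$. The $\e_{\s,k}$ are
distinct, so $\Gal(\Qb/\s F)$ permutes the $\xi_k$ in the same way as
the $\alpha_{\s,k}$. The quotients $\xi_k/\xi_l$ are roots of unity of
degree at most $dn^2$, and hence lie in $\Omega$. If $n\geq3$, we
apply the transposition $(l\,l')$ to $\xi_k/\xi_l$, with
$k\neq l,l'$, and find $\xi_l=\xi_{l'}$.

If $n=2$, the transposition gives $\xi_2=\pm\xi_1$. Suppose that
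$\xi_2=-\xi_1$. Then $\xi_1^2=-\s(b'/b)$ has even valuations outside
$S$, so $\xi_1\in\Omega$. This is impossible, as the transposition
moves $\xi_1$.

In all cases the $\xi_k$ are equal. Their common value lies in
$\s F$, and so $[P']=[P]$.
\end{proof}

\subsection{Counting coincidences}
For $Z\subset\RR^q$ let $Z^{\mathrm{alg}}$ be the union of the
connected semialgebraic subsets of $Z$ of positive dimension. We use
Pila's extension \cite[Theorem 1.6]{Pi} of the theorem of Pila and
Wilkie \cite{PW}:
\begin{quote}
\emph{If $Z$ is definable in an o-minimal structure, then for all
$k\geq1$ and $\eta>0$ the set $Z\smallsetminus Z^{\mathrm{alg}}$
contains $O_{Z,k,\eta}(B^\eta)$ points whose coordinates are algebraic
of degree at most $k$ and of absolute multiplicative height at most
$B$.}
\end{quote}
The real exponential field is o-minimal \cite{Wi}. The plan of playing
this bound against a large supply of algebraic points is that of Pila
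and Zannier \cite{PZ}.

For a subspace $\mathfrak a\subset\RR^q$ defined over $\QQ$, consider
the definable set
\[ Z_{\mathfrak a}=\bigl\{(u,u')\in\RR_{>0}^q\times\RR_{>0}^{q'}:\
\log u\in\mathfrak a,\ \|\log u\|=\|\log u'\|\bigr\}. \]

\begin{lem}\label{lem-alg}
If $(u,u')\in Z_{\mathfrak a}^{\mathrm{alg}}$, then
$\langle m,\log u\rangle=\langle m',\log u'\rangle$ for some non-zero
$m\in\mathfrak a\cap\ZZ^q$ and some $m'\in\ZZ^{q'}$.
\end{lem}

\begin{proof}
By curve selection, $(u,u')$ is an endpoint of a non-constant analytic
arc $(u(t),u'(t))$ in $Z_{\mathfrak a}$ whose coordinates are
algebraic functions. These extend to meromorphic functions on a
connected compact Riemann surface. Choose a point where one of them
has a zero, and let $(m,m')\neq0$ be the vector of their orders at
that point.

The relations $\log u\in\mathfrak a\otimes\CC$ and
$\langle\log u,\log u\rangle=\langle\log u',\log u'\rangle$, with the
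complex bilinear form, persist under analytic continuation. Continue
the logarithms from the arc to a neighborhood of the chosen point, go
$k$ times around it, and return along the same path. This adds
$2\pi ik(m,m')$ to them. So $m\in\mathfrak a$, and comparison of the
coefficients of $k^2$ and $k$ gives
\[ \|m\|=\|m'\|,\qquad
\langle m,\log u(t)\rangle=\langle m',\log u'(t)\rangle. \]
The first equality shows that $m\neq0$. The second extends to the
endpoint by continuity.
\end{proof}

\subsection{Proof of Proposition \ref{prop-iso}}
Suppose that $(*)$ fails for all of the $\gg N$ polynomials $P$ in
Lemma~\ref{lem-supply}. For each $P$ choose an offending element
$\dt\in\G_i$, and let $P'$ be the reduced characteristic polynomial of
a representative in $D_i^\times\cap U_i$. Its constant term $b'$ is
admissible.

Let $\mathfrak a$ be the smallest subspace defined over $\QQ$ that
contains $\log u(P)$. Then $(u(P),u(P'))\in Z_{\mathfrak a}$. Let
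$\kappa$ denote complex conjugation. For an integer vector $m$, the
positive number $\exp(2\langle m,\log u(P)\rangle)$ has class
\begin{equation}\label{class}
(1+\kappa)\sum_{\s,k}m_{\s,k}\,\e_{\s,k}\ \in V(P).
\end{equation}
So $m$ is orthogonal to $\mathfrak a$ if and only if \eqref{class}
vanishes. By \eqref{irr} this condition depends only on the way in
which $\kappa$ permutes the pairs $(\s,k)$. Hence only finitely many
sets $Z_{\mathfrak a}$ arise, independently of $N$.

The point $(u(P),u(P'))$ is not in $Z_{\mathfrak a}^{\mathrm{alg}}$.
Otherwise take $m,m'$ as in Lemma~\ref{lem-alg}. Since
$m\in\mathfrak a$ is non-zero, it is not orthogonal to $\mathfrak a$,
and the class \eqref{class} is non-zero. It equals the corresponding
class for $m'$ in $V(P')$. Lemma~\ref{lem-galois} then contradicts the
choice of $\dt$.

Next we count the points. If two of our polynomials have the same
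vector $u$, they satisfy the hypotheses of Lemma~\ref{lem-galois}. A
type contains at most $n$ polynomials with constant term $b$. So at
most $2dn$ of our polynomials share a vector $u$, and we have $\gg N$
distinct points.

Their coordinates have degree at most $2(dn)^2$. The coefficients of
$P$ have bounded denominators and size $N^{O(1)}$. Hence $u(P)$ has
height $N^{O(1)}$, and $\ell(P')=\ell(P)=O(\log N)$. Since $U_i$ is
compact modulo the center, the roots of $P'$ have equal absolute
values at each finite place. So the numbers
$(\alpha'_{\s',k})^n/\s'b'$ are algebraic units. By \eqref{length}
all their conjugates have size $N^{O(1)}$. Thus $u(P')$ has height
$N^{O(1)}$ as well.

For small $\eta$ and large $N$ this contradicts the counting theorem.
\qed

\section{Comparison, first stage}\label{sect-first}
Now we assume that $\G_1\backslash X$ and $\G_2\backslash X$ are
isospectral. Let $J$ be the disjoint union of $J_1$ and $J_2$. For
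$j\in J_i$ we regard $D_i$ as an algebra $D^j$ over $F$ by means of
$j$. We write $U^j$ for the level $U_i$ in this algebra, $c_j$ for the
constant in Proposition~\ref{prop-tf}, and $s_j=(-1)^i$.

All $D^j$ ramify at the same set $R$ of real places. We choose
isomorphisms of $F_\infty$-algebras $D^j_\infty\cong D_{1,\infty}$, so
that all trace formulas refer to the same group $H$. In $G$ this
replaces $\G_i$ by a conjugate. For admissible $b$ and a monic
polynomial $P\in F_S[x]$ of degree $n$ with invertible constant term,
put
\begin{equation}\label{Phi}
\Phi_b(P)=\sum_{j\in J}s_j\,c_j\,O_P(\one_{U^j_b}).
\end{equation}
A change of the measure on the centralizer multiplies all terms by the
same positive number.

\begin{prop}\label{prop-first}
We have $|J_1|=|J_2|>0$. If $b$ is admissible and positive at the
places in $R$, then $\Phi_b(P^*)=0$ for all separable $P^*\in F_S[x]$
with constant term $b$.
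\end{prop}

\begin{proof}
Every polynomial close to $P^*$ belongs to a nearby element of the
same \'etale algebra, and orbital integrals are locally constant on
the regular elements of a torus. So each term of \eqref{Phi} is
constant on a neighborhood of $P^*$, for a suitable choice of
measures. Ask that the polynomial \eqref{poly} lie in this
neighborhood and satisfy the condition in \eqref{pos}. This defines a
non-empty open set of $a\in\A_f^{n-1}$, whose intersection with
$F^{n-1}$ contains a progression. Choose $P$ in it as in
Proposition~\ref{prop-iso}.

The isomorphisms $j$ that appear in $(*)$ belong to $J_i$. To see
this, note that the number of real places outside $R_i$ is the number
of factors $\mathfrak{sl}_n(\RR)$ of $\mathfrak g$. Since
$F\cong F_i$, this gives $|R_i|=|R|$. At a real place outside $R$ the
polynomials $P$ and $P^\vee$ have simple real roots. Such a polynomial
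does not occur in $M_{n/2}(\mathbb H)$. Hence $R_i\subset j(R)$, and
equality holds.

Let $\Tc_i$ be the set of types $[jP]$ and $[jP^\vee]$ with
$j\in J_i$. Let $W_i[Q]$ be the sum of the $W_\dt$ over the conjugacy
classes of type $[Q]$ in $\G_i$. Isospectrality, property $(*)$ and
Lemma~\ref{lem-wave}\,a) show that
\begin{equation}\label{smooth}
\sum_{[Q]\in\Tc_1}W_1[Q]-\sum_{[Q]\in\Tc_2}W_2[Q]
\quad\text{is smooth at }\ell(P).
\end{equation}
A generic polynomial is irreducible over $\Omega$. So
Lemma~\ref{lem-single} applies to each $D^j$, and for $j\in J_i$
\begin{equation}\label{Wj}
W_i[jP^\vee]=W_i[jP]
=c_j\,O_P(\one_{U^j_b})\cdot\frac{\tau(P)}{\iota(P)}\,O_P(e_b)\,W_P .
\end{equation}
The factor after the dot does not depend on $j$. It is not smooth at
$\ell(P)$, by \eqref{pos} and Lemma~\ref{lem-wave}\,b).

First take $b=(-1)^n$, and let $P^*$ belong to a regular element of
reduced norm one close to $1$ in $D_{1,S}^\times$. Then the
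coefficient $c_jO_P(\one_{U^j_b})$ is positive for
$j=\mathrm{id}\in J_1$, and it is non-negative for all $j$. So
\eqref{smooth} forces $\Tc_2\neq\emptyset$, and $J_2$ is not empty.
Composition with any $j_0\in J_2$ is a bijection $J_1\to J_2$.

Now let $b$ and $P^*$ be arbitrary again. The group
$J_1\times\{\pm1\}$ acts transitively on $\Tc_1$, and $j_0$ maps
$\Tc_1$ bijectively onto $\Tc_2$. So all fibers of the two maps
$J_i\times\{\pm1\}\to\Tc_i$ have the same size. By \eqref{Wj} the
distribution in \eqref{smooth} is a non-zero constant times
$\Phi_b(P)W_P$. Therefore $\Phi_b(P)=0$, and hence $\Phi_b(P^*)=0$.
\end{proof}

\section{Comparison, second stage}\label{sect-second}
Proposition~\ref{prop-first} no longer refers to lengths or to
genericity. It remains to admit polynomials with multiple roots.

\subsection{Local transfer}
We use three known facts, as in the usual comparison of $D^\times$ with
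$\GL_n$. In the first two, $v$ is a finite place.
\begin{enumerate}
\item[(L1)] For $f\in C_c^\infty(D_v^\times)$ there is
$f^*\in C_c^\infty(\GL_n(F_v))$ such that $O_P(f^*)=e_v(P)\,O_P(f)$
for every monic $P$ of degree $n$ with $P(0)\neq0$. Here
$e_v(P)=\pm1$ is the Kottwitz sign of the centralizer in $D_v^\times$,
and the right hand side is zero if $P$ does not occur in $D_v$. For
separable $P$ this is in \cite{DKV84}. The extension to all semisimple
classes is \cite[\S3, Proposition 2]{Ko88}.
\item[(L2)] If all regular semisimple orbital integrals of a function
in $C_c^\infty(\GL_n(F_v))$ vanish, then every invariant distribution
vanishes on it. This is Harish-Chandra's density theorem; see
\cite[Theorem 0]{Ka}.
\item[(L3)] The Kottwitz sign of a quasi-split group, in particular of
a torus, is $1$. For a connected reductive group over $F$, the product
of the signs over all places is $1$; see \cite{Ko83}.
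\end{enumerate}
Statements (L1) and (L2) extend to $F_S$, one place at a time.

\subsection{Singular classes}

\begin{prop}\label{prop-second}
Let $P_0\in\mathcal P$ occur in $D_{1,\infty}$, and suppose that its
constant term $b$ is admissible. Then $\Phi_b(P_0)=0$.
\end{prop}

\begin{proof}
Since $P_0$ occurs in $D_{1,\infty}$, the number $b$ is positive at
the places in $R$. If $P\in F_S[x]$ is close to $P_0$, then
$P(0)=bw^n$ with $w\in F_S^\times$ close to $1$. Multiplication by
such $w$ preserves the compact open sets $U^j_b$, and $w^{-n}P(wx)$
has constant term $b$. Proposition~\ref{prop-first} thus gives
$\Phi_b(P)=0$ for all separable $P$ in a compact open neighborhood
$\mathcal N$ of $P_0$.

Let $f_j^*$ correspond to $\one_{U^j_b}$ as in (L1). Multiply
$\sum_js_jc_jf_j^*$ by the characteristic function of the set of
elements with characteristic polynomial in $\mathcal N$. All regular
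semisimple orbital integrals of the resulting function vanish. By (L2)
so does its orbital integral at $P_0$. This means that
\begin{equation}\label{signs}
\sum_{j}\Bigl(\prod_{v\mid S}e^j_v(P_0)\Bigr)
s_j\,c_j\,O_{P_0}(\one_{U^j_b})=0,
\end{equation}
where the sum is over those $j$ for which $P_0$ occurs in $D^j_S$.

For such $j$ the polynomial $P_0$ occurs at all places, and hence in
$D^j$. The centralizer is quasi-split at the finite places outside
$S$. By (L3) the sign in \eqref{signs} equals the product of the signs
at the infinite places, which does not depend on $j$. So \eqref{signs}
states that $\Phi_b(P_0)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-main}}
We apply Proposition~\ref{prop-tf} to all $D^j$, with the same
$\ph\in C_c^\infty(H)$ and $T\in\Hc(F)$. The factors $\tau(P)$,
$\iota(P)$, $O_P(\ph)$ and $O_P(T_b)$ do not depend on $j$. Hence
\[ \sum_{j\in J}\frac{s_j}{h_{U^j}}\tr(\ph\otimes T\mid\Lc_{U^j})
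=\sum_{[P]}\frac{\tau(P)}{\iota(P)}\,O_P(\ph)\,\Phi_b(P)\,O_P(T_b). \]
If $P$ does not occur in $D_{1,\infty}$, then $O_P(\ph)=0$. Otherwise
$\Phi_b(P)=0$ by Proposition~\ref{prop-second}. So the right hand side
vanishes. By linear independence of characters
\cite[Lemma 16.1.1]{JL} there is an isomorphism
\[ \bigoplus_{j\in J_1}\Lc_{U^j}^{\oplus h_2}\ \cong\
\bigoplus_{j\in J_2}\Lc_{U^j}^{\oplus h_1} \]
that commutes with $H$ and with $\Hc(F)$. For $j\in J_i$, the
$\lambda$-eigenspace in $\Hom_H(\pi,\Lc_{U^j})$ has dimension
$m_{U_i}(\pi,j\lambda)$, because conjugation in $G$ does not change
the class of $\pi$. This proves \eqref{mainH}. We sum over $\lambda$,
use \eqref{sumlambda}, and divide by $|J_1|=|J_2|$ to obtain
\eqref{main}.\qed

\section{Individual lattices}

\subsection{Homogeneous levels}\label{sect-hom}
For a homogeneous level all terms in the average over the genus are
equal. So \eqref{main} gives the non-trivial implication in
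Corollary~\ref{cor-hom}.

A level $U$ is homogeneous if $\nr$ maps its normalizer in
$D_f^\times$ onto $C_U$, since each double coset then contains an
element $g$ with $gUg^{-1}=U$. The normalizer always contains the
center. If its image under $\nr$ also contains all finite unit ideles,
then the cokernel in $C_U$ is a quotient of the narrow class group of
$F$ modulo $n$-th powers. In that case $U$ is homogeneous as soon as
the narrow class number is prime to $n$.

This applies to the level attached in \S\ref{sect-cong} to a principal
congruence subgroup of the norm one units of a maximal order. By
strong approximation that level is normalized by all local units of
the order. It applies also to the subgroups of type
$\G_0(\mathfrak n)$ and $\G_1(\mathfrak n)$, with $\mathfrak n$ prime
to the discriminant of $D$. Their levels are normalized by the local
units that are diagonal at $\mathfrak n$. This gives statement (i) of
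the introduction. Statement (iii) is the case of spherical $\pi$. The
first part of (ii) follows from \cite{DeG}, and (iv) is \eqref{mainH}
with $|J_1|=1$.

\subsection{Arbitrary levels}
We pass from the genus to its members by the twisting argument of
Labesse and Langlands \cite{LL}, which is applied to isospectrality in
\cite{Ra07} and \cite{BP}.

Let $\mathcal M=\Hom_H(\pi,\Lc_U)$, a space of finite dimension. A
character $\omega$ of $C_U$ acts on it through multiplication by
$\omega\circ\nr$. The operator $h_U^{-1}\sum_\omega\omega$ is the
projection onto $\Hom_H(\pi,L^2(\G_U\backslash H))$. Hence
\[ m(\pi,\G_U)=\frac1{h_U}\sum_\omega\tr(\omega\mid\mathcal M). \]
The space $\mathcal M$ is the direct sum of its isotypic parts for the
automorphic representations $\Pi$ of $D_\A^\times$, and $\omega$ maps
the part of $\Pi$ to that of $\Pi\otimes(\omega\circ\nr)$. If $\pi$ is
not cyclic for $U$, then no $\omega\neq1$ preserves a non-zero part.
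Only the term $\omega=1$ remains, and $m(\pi,\G_U)$ equals the average
over the genus. Together with \eqref{main} this proves
Corollary~\ref{cor-cyc}, and with it the second part of (ii).

\begin{thebibliography}{DKV84}

\bibitem[BP]{BP} A.~Bartel, A.~Page: \emph{Vign\'eras orbifolds:
isospectrality, regulators, and torsion homology}; arXiv:2407.07240.

\bibitem[BPR]{BPR} C.~Bhagwat, S.~Pisolkar, C.S.~Rajan:
\emph{Commensurability and representation equivalent arithmetic
lattices}; arXiv:1207.3891.

\bibitem[Cha]{Cha} J.~Chazarain: \emph{Formule de Poisson pour les
vari\'et\'es riemanniennes}; Invent. Math. 24 (1974), 65--82.

\bibitem[Che]{Che} C.~Chevalley: \emph{Deux th\'eor\`emes
d'arithm\'etique}; J. Math. Soc. Japan 3 (1951), 36--44.

\bibitem[DKV84]{DKV84} P.~Deligne, D.~Kazhdan, M.-F.~Vign\'eras:
\emph{Repr\'esentations des alg\`ebres centrales simples
$p$-adiques}; in: Repr\'esentations des groupes r\'eductifs sur un
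corps local, Hermann, 1984, 33--117.

\bibitem[DeG]{DeG} D.~DeTurck, C.~Gordon: \emph{Isospectral
deformations II: trace formulas, metrics, and potentials}; Comm. Pure
Appl. Math. 42 (1989), 1067--1095.

\bibitem[DR]{DR} P.G.~Doyle, J.P.~Rossetti: \emph{Laplace-isospectral
hyperbolic 2-orbifolds are representation-equivalent};
arXiv:1103.4372.

\bibitem[DuG]{DuG} J.J.~Duistermaat, V.~Guillemin: \emph{The spectrum
of positive elliptic operators and periodic bicharacteristics};
Invent. Math. 29 (1975), 39--79.

\bibitem[DKV79]{DKV79} J.J.~Duistermaat, J.A.C.~Kolk,
V.S.~Varadarajan: \emph{Spectra of compact locally symmetric manifolds
of negative curvature}; Invent. Math. 52 (1979), 27--93.

\bibitem[JL]{JL} H.~Jacquet, R.P.~Langlands: \emph{Automorphic forms
on $\GL(2)$}; Lecture Notes in Math. 114, Springer, 1970.

\bibitem[KM]{KM} J.~Katz, D.B.~McReynolds: \emph{Isospectral
congruence manifolds, spectral rigidity, and a converse to
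Vign\'eras}; arXiv:2610.39874.

\bibitem[Ka]{Ka} D.~Kazhdan: \emph{Cuspidal geometry of $p$-adic
groups}; J. Analyse Math. 47 (1986), 1--36.

\bibitem[Ko83]{Ko83} R.E.~Kottwitz: \emph{Sign changes in harmonic
analysis on reductive groups}; Trans. Amer. Math. Soc. 278 (1983),
289--297.

\bibitem[Ko88]{Ko88} R.E.~Kottwitz: \emph{Tamagawa numbers}; Ann. of
Math. 127 (1988), 629--646.

\bibitem[LL]{LL} J.-P.~Labesse, R.P.~Langlands:
\emph{$L$-indistinguishability for $\SL(2)$}; Canad. J. Math. 31
(1979), 726--785.

\bibitem[LaLi]{LaLi} E.A.~Lauret, B.~Linowitz: \emph{The spectral
geometry of hyperbolic and spherical manifolds: analogies and open
problems}; arXiv:2305.10950.

\bibitem[Pe]{Pe} H.~Pesce: \emph{Vari\'et\'es hyperboliques et
elliptiques fortement isospectrales}; J. Funct. Anal. 134 (1995),
363--391.

\bibitem[Pi]{Pi} J.~Pila: \emph{On the algebraic points of a definable
set}; Selecta Math. 15 (2009), 151--170.

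\bibitem[PW]{PW} J.~Pila, A.J.~Wilkie: \emph{The rational points of a
definable set}; Duke Math. J. 133 (2006), 591--616.

\bibitem[PZ]{PZ} J.~Pila, U.~Zannier: \emph{Rational points in
periodic analytic sets and the Manin--Mumford conjecture}; Rend.
Lincei Mat. Appl. 19 (2008), 149--162.

\bibitem[PR]{PR} G.~Prasad, A.S.~Rapinchuk: \emph{Weakly commensurable
arithmetic groups and isospectral locally symmetric spaces}; Publ.
Math. IH\'ES 109 (2009), 113--184.

\bibitem[Ra07]{Ra07} C.S.~Rajan: \emph{On isospectral arithmetical
spaces}; Amer. J. Math. 129 (2007), 791--806.

\bibitem[Ra10]{Ra10} C.S.~Rajan: \emph{Some questions on spectrum and
arithmetic of locally symmetric spaces}; in: Algebraic and arithmetic
structures of moduli spaces (Sapporo 2007), 137--157; arXiv:1010.5411.

\bibitem[Su]{Su} T.~Sunada: \emph{Riemannian coverings and isospectral
manifolds}; Ann. of Math. 121 (1985), 169--186.

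\bibitem[Vi]{Vi} M.-F.~Vign\'eras: \emph{Vari\'et\'es riemanniennes
isospectrales et non isom\'etriques}; Ann. of Math. 112 (1980),
21--32.

\bibitem[Wi]{Wi} A.J.~Wilkie: \emph{Model completeness results for
expansions of the ordered field of real numbers by restricted Pfaffian
functions and the exponential function}; J. Amer. Math. Soc. 9 (1996),
1051--1094.

\end{thebibliography}

\end{document}
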